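\documentclass[12pt]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\Conj}{Conj}
\DeclareMathOperator{\Fit}{Fit}
\DeclareMathOperator{\ord}{ord}
\newcommand{\NC}{\textsf{\upshape NC}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calT}{\mathcal{T}}
\newcommand{\calU}{\mathcal{U}}

\title{On Parallel Reductions of Canonization and Search\\ for Graph Isomorphism}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

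\maketitle

\begin{abstract}
Gurevich showed that a polynomial-time complete invariant of graphs can be
turned into a polynomial-time canonical labeling. Köbler and Verbitsky asked
whether the same is true for \NC. We prove that it is, for every class of
colored graphs. The reduction makes $O(\log^2 n)$ rounds of parallel queries,
and it also reduces finding an isomorphism to deciding isomorphism in \NC. If
the reduction may take polynomial time, we show that one round is enough: an
isomorphism and the full automorphism group can be computed with nonadaptive
queries to Graph Isomorphism.
\end{abstract}

\section{Introduction}

A function~$f$ is a \emph{complete invariant} for a class of graphs if it takes
the same value on two graphs of the class exactly when they are isomorphic. A
\emph{canonical labeling} numbers the vertices of each graph so that isomorphic
graphs become equal. A complete invariant allows us to \emph{decide}
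isomorphism. A canonical labeling does more: it \emph{finds} an isomorphism,
and it selects a representative of each isomorphism type.

For polynomial time, the extra power costs nothing. Gurevich~\cite{Gur97}
obtains a canonical labeling from any complete invariant, and there is a similar
reduction from search to decision~\cite{KST93}. Both reductions individualize
one vertex after another. They can take about $n$ consecutive steps on an
$n$-vertex graph, which makes them useless for parallel or space-efficient
algorithms. In these settings, canonicity has been obtained class by class. For
instance, Köbler, Kuhnert, and Verbitsky~\cite{KKV14} construct canonical models
of Helly circular-arc graphs in logarithmic space by way of the hypergraph of
maximal cliques, and Chandoo~\cite{Cha17} extends their flipping technique to
further circular-arc graphs.

Köbler and Verbitsky~\cite[Question~1.1]{KV08} asked for a general explanation:
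does a complete invariant in \NC\ always yield a canonical labeling in \NC? They
proved this for hereditary classes with balanced separators of constant size,
and for classes where individualizing a constant number of vertices destroys all
automorphisms. They left it open already for graphs on a fixed surface and for
minor-closed classes. Levet, Rombach, and Sieger~\cite{LRS23} later treated
graphs of bounded rank-width, again using the structure of the class.

We answer the question with no structural assumption. As in the results
of~\cite{KV08}, the invariant has to be available for the class~$\calC^*$ of all
vertex colorings of graphs in~$\calC$. If $\calC$ consists of all graphs, this
is no restriction, since colors can be replaced by gadgets. A \emph{batch} is a
set of polynomially many oracle queries that are asked simultaneously.

\begin{theorem}\label{thm:canon}
Let $\calC$ be any class of graphs, and let $f$ be a complete invariant
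for~$\calC^*$. A canonical labeling for~$\calC^*$ is computable by an \NC\
algorithm that makes $O(\log^2 n)$ batches of queries to~$f$. In particular, if
$f$ is computable in \NC, or in polylogarithmic space, then so is a canonical
labeling.
\end{theorem}

For example, suppose that the Weisfeiler--Leman algorithm of a fixed dimension
distinguishes all non-isomorphic graphs in~$\calC^*$ within polylogarithmically
many rounds. This gives a complete invariant in \NC~\cite{GV06}, and hence now
a canonical labeling in \NC. As another example, let $\calC$ be a class of
intersection graphs whose models can be constructed in \NC. If $\calC^*$ has any
complete invariant in \NC, then canonical models can be constructed in \NC,
simply by relabeling the input first.

Köbler and Verbitsky also questioned whether the reduction from search to
decision survives in the parallel setting. Our algorithm shows that it does.

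\begin{theorem}\label{thm:search}
Given colored graphs $X$ and~$Y$, an \NC\ algorithm with $O(\log^2 n)$ batches of
queries to Graph Isomorphism computes generators of $\Aut(X)$ and, if
$X\cong Y$, an isomorphism from $X$ to~$Y$.
\end{theorem}

One can go on to ask whether any adaptivity is needed. Lozano and
Torán~\cite{LT92} showed that a nontrivial \emph{automorphism} can be found with
nonadaptive queries to the corresponding decision problem. Agrawal and
Arvind~\cite{AA96} extended this to any fixed number of automorphisms, and
Arvind and Torán~\cite{AT01} to the intersection of permutation groups. These
methods work at the bottom of a stabilizer chain, where the image of one more
point determines a group element. To our knowledge, the case of Graph
Isomorphism has remained open. We settle it as well.

\begin{theorem}\label{thm:one}
Given colored graphs $X$ and~$Y$, a deterministic polynomial-time algorithm with
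a single batch of queries to Graph Isomorphism computes generators of $\Aut(X)$
and, if $X\cong Y$, an isomorphism from $X$ to~$Y$.
\end{theorem}

Thus, finding and counting isomorphisms are both truth-table reducible to the
decision problem. It also follows that Graph Isomorphism has a nonadaptive
program checker, because the checker of Blum and Kannan~\cite{BK95} uses
adaptivity only to find an isomorphism.

In all three theorems, every query concerns colorings of the input graphs. The
theorems therefore apply to any class of graphs separately. The proofs depend on
the classification of finite simple groups through the results that we cite.

\paragraph{Our strategy.}
A complete invariant reveals the orbits of $\Aut(X)$ on pairs of vertices and
gives them canonical names. From these we can read off block systems on which
the group acts primitively. In Section~\ref{s:marking} we show how to
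\emph{mark} such a system so that little symmetry is left on it, and so that
every nontrivial normal subgroup is transitive on the possible markings.

The algorithm in Section~\ref{s:canon} marks many systems at once. It lists the
systems and marks each one on which the kernel of the preceding ones acts
nontrivially. This kernel is normal, so all ways of choosing the markings are
equivalent. The action on the unmarked systems is determined by the marked ones.
The difficulty is that an unmarked system has to wait for others, which may in
turn be waiting. We control the waiting time by listing the systems in the order
of the work that remains to be done on them.

The proof of Theorem~\ref{thm:one} is independent of this. Suppose that an
automorphism~$g$ takes $i$ to~$j$ and $k$ to~$i$. Then $g$ is an isomorphism
between two colorings of~$X$, and the automorphism groups of both lie in the
stabilizer of~$i$. So if we climb the stabilizer chain, we only ever need
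isomorphisms between graphs whose groups are \emph{already known}. Queries about
quadruples of vertices tell us how the orbits of these groups on pairs
correspond. We show that this information suffices
(Section~\ref{s:one}). Sylow 2-subgroups reduce the remaining ambiguity
essentially to a solvable group, where Luks's algorithm~\cite{Luks82} applies.
The group theory for this is prepared in Sections~\ref{s:gluing}
and~\ref{s:primitive}. Known automorphisms and solvable groups are also combined,
in a different way, in Schweitzer's work on tournaments~\cite{Sch17}.

\section{Formal definitions}

\paragraph{Colored graphs.}
A \emph{colored graph} has a binary string attached to each vertex, and
isomorphisms must preserve these strings. For vertex sets $U_1,\dots,U_k$, we
obtain $(X;U_1,\dots,U_k)$ from~$X$ by appending to the color of each vertex the
$k$ bits that record its membership in the sets. We abbreviate $\{v\}$ to~$v$.
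The isomorphisms from $(X;U_1,\dots,U_k)$ to $(Y;W_1,\dots,W_k)$ are exactly the
isomorphisms from $X$ to~$Y$ taking each $U_i$ onto~$W_i$.

The values of an invariant are strings of polynomial length. An invariant that
only accepts the colors $1,\dots,n$ can be used for our purposes: replace the
colors by their ranks and add the sorted list of colors to the output.

\paragraph{Permutation groups.}
Maps act on the right, and logarithms are binary. If a group~$A$ acts on a
set~$\Sigma$, then $A^\Sigma$ is the induced permutation group. The setwise
stabilizer of~$\Delta$ is~$A_\Delta$. An \emph{orbital} is an orbit on ordered
pairs, which we view as a directed graph. In a transitive group, the connected
components of an orbital form a block system, and the group is primitive iff all
non-diagonal orbitals are connected. Every nontrivial normal subgroup of a
primitive group is transitive. Primitive groups are assumed to have degree at
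least~2. For these facts and the O'Nan--Scott theorem, see~\cite{DM96}.

\paragraph{Systems.}
Let $H$ be a permutation group on the vertex set. A \emph{system} for~$H$ is a
family~$\calU$ of pairwise disjoint nonempty vertex sets that are permuted
by~$H$. The family need not cover all vertices. It is \emph{primitive} if
$H^\calU$ is primitive. A system~$\calP$ is a \emph{quotient} of~$\calU$ if its
members are unions of members of~$\calU$. A subfamily of a system is used as a
vertex set by taking its union.

\section{Marking a primitive group}\label{s:marking}

We use Cameron's classification of large primitive groups~\cite{Cam81} in the
form given by Maróti.

\begin{lemma}[Maróti~\cite{Mar02}]\label{lem:maroti}
Let $L$ be a primitive group on a set~$\Omega$ of size~$m$. Then
$|L|\le m^{1+\log m}$, or $L$ is one of four Mathieu groups, or the following
holds. There is a set~$I$, divided into $r$ classes of size~$a$, such that
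$\Omega$ can be identified with the family of subsets of~$I$ having exactly $s$
elements in each class, and
$\Alt(a)^r\le L\le\Sym(a)\wr\Sym(r)$.
\end{lemma}

In the last case we may assume $1\le s\le a/2$, and we put $k=rs$. Then
$m=\binom as^r\ge\max(a^r,2^k)$. If $a<3k+2$, it follows that
\[
\log|L|\le a\log m+r\log r=O(\log^2m).
\]
We can therefore fix an integer~$c_0$ such that every primitive group of order
greater than $2^{c_0\lceil\log m\rceil^2}$ belongs to the last case and has
$a\ge3k+2$. We call such groups \emph{large} and all other primitive groups
\emph{small}. A large group is transitive on the classes, since otherwise the
intersections with an invariant union of classes would define a nontrivial block
system.

For $u\in I$, let $\Omega_u=\{x\in\Omega: u\in x\}$. The next lemma is a variant
of the procedure of Babai, Luks, and Seress~\cite{BLS87} for finding the natural
action.

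\begin{lemma}\label{lem:natural}
The orbitals of a large group determine the sets~$\Omega_u$ and their division
into classes. These can be computed from the orbitals in \NC.
\end{lemma}

\begin{proof}
Call $x,y\in\Omega$ adjacent if $|x\setminus y|=1$. The adjacent pairs form one
orbital, of out-degree $k(a-s)$. Suppose that $|x\setminus y|\ge2$. Then the
orbit of~$y$ under the stabilizer of~$x$ in $\Alt(a)^r$ has at least
$\binom{a-s}2$ elements, and this exceeds $k(a-s)$ as $a-s\ge2k+2$. Hence
adjacency is the unique smallest non-diagonal orbital. The distance from $x$
to~$y$ in this graph is $|x\setminus y|$. We can thus recognize the disjoint
pairs as those at maximum distance.

Let $x\setminus y=\{u\}$. The sets $z\in\Omega$ that meet~$x$ but not~$y$ are
those that contain~$u$ and avoid~$y$. A set $w\in\Omega$ meets all of them iff
$u\in w$. Indeed, if $u\notin w$, we can choose~$z$ disjoint from $y\cup w$,
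because $a\ge3s$. In this way the pair $(x,y)$ yields~$\Omega_u$. Every $u\in I$
occurs, and two distinct elements lie in one class iff they are obtained from
$(x,y)$ and $(y,x)$ for some adjacent $x$ and~$y$.
\end{proof}

\begin{definition}
A \emph{marking} for a primitive group~$L$ on~$\Omega$ is a sequence of subsets
of~$\Omega$ of the following form. If $L$ is small, it consists of a single
one-element set. If $L$ is large, choose a sequence of $a-2$ distinct elements
in each class, and let $J_i$ be the set of the $i$th terms of these sequences.
The marking is $(U_1,\dots,U_{a-2})$, where $U_i=\bigcup_{u\in J_i}\Omega_u$.
\end{definition}

By Lemma~\ref{lem:natural}, some marking can be computed in \NC\ from the order
and the orbitals of~$L$. Moreover, a bijection conjugating~$L$ to another
group takes markings to markings.

\begin{lemma}\label{lem:marking}
Let $L$ be primitive of degree~$m$. Every nontrivial normal subgroup of~$L$ is
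transitive on the markings. The stabilizer of a marking is a proper subgroup
of order $2^{O(\log^2m)}$.
\end{lemma}

\begin{proof}
For small groups there is nothing to prove. If $L$ is large, then $\Alt(a)^r$ is
a minimal normal subgroup with trivial centralizer, so it lies in every
nontrivial normal subgroup. It is transitive on the markings because $\Alt(a)$
is $(a-2)$-transitive.

If $u\notin J_i$, some member of~$\Omega$ contains~$u$ and avoids~$J_i$. Hence
$J_i=\{u:\Omega_u\subseteq U_i\}$, and the stabilizer of the marking preserves
each~$J_i$. An element of the stabilizer is therefore determined by its action
on the classes and on the two unchosen elements of each class. This bounds the
order by $2^rr!$, where $r\le\log m$. The stabilizer is proper as there is more
than one marking.
\end{proof}

\section{A canonical labeling in parallel}\label{s:canon}

The algorithm for Theorem~\ref{thm:canon} constructs colored graphs
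$X=X_0,X_1,\dots$, each refining the colors of its predecessor. Let
$H_t=\Aut(X_t)$. These groups decrease, so a system for~$H_t$ remains a system
at all later times. We write $\ord_t(\calU)=|H_t^\calU|$ and say that $\calU$ is
\emph{frozen at time~$t$} if $\ord_t(\calU)=1$. A quotient of a frozen system is
frozen.

The number $\ord_t(\calU)$ can be found with one batch. More generally, if
$\{U_1,\dots,U_m\}$ is a system for $\Aut(Z)$, the order of the induced group is
\begin{equation}\label{eq:order}
\prod_{i=1}^m\bigl|\{\,j:\ (Z;U_1,\dots,U_{i-1},U_i)\cong(Z;U_1,\dots,U_{i-1},U_j)\,\}\bigr|.
\end{equation}

Each vertex has a stack of systems, which is initially empty. Round~$t$ consists
of the following steps.

\begin{description}
\item[\it Step 1.]
Compute $f(X_t;u,v)$ for all vertices $u$ and~$v$. These values identify the
orbitals of~$H_t$ and order them linearly. If the values $f(X_t;v,v)$ are
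pairwise distinct, then $H_t=1$. In this case, number the vertices by increasing
value and stop.

The order of the orbitals induces two other orders. First, a system is determined
by the relation of lying in the same member, which is a union of orbitals. So we
can order all systems lexicographically. Second, two pairs $(U,U')$ and $(W,W')$
of members of~$\calU$ are in one orbital of~$H_t^\calU$ iff $U\times U'$ and
$W\times W'$ meet a common orbital of~$H_t$. So we know the orbitals
of~$H_t^\calU$, and we order them by the first orbital of~$H_t$ that they meet.

\item[\it Step 2.]
For each vertex~$v$, pop the frozen systems from the top of its stack. Let
$\calU$ be the system now on top. If the stack is empty, let $\calU$ instead
consist of the one-element subsets of the orbit~$v^{H_t}$, and do nothing more
if this orbit is~$\{v\}$.

Push a primitive quotient of~$\calU$, found as follows. Start with the first
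orbit of~$H_t$ on~$\calU$ that has more than one member. While the current system
has a disconnected non-diagonal orbital, take the first such orbital and merge
the members within each component. There are at most $\log n$ iterations.

\item[\it Step 3.]
For each distinct system~$\calP$ pushed in this round, compute $\ord_t(\calP)$
and choose a marking for~$H_t^\calP$. Let $S$ be its stabilizer in~$H_t^\calP$,
and compute $|S|$ by~\eqref{eq:order}. Define the \emph{weight} of~$\calP$ as
$w=1+\lfloor\log|S|\rfloor$. By Lemma~\ref{lem:marking}, the weight does not
depend on the marking, and
\begin{equation}\label{eq:weight}
1\le w\le\lfloor\log\ord_t(\calP)\rfloor,\qquad w=O(\log^2|\calP|).
\end{equation}

\item[\it Step 4.]
List these systems as $\calP_1,\dots,\calP_N$ by increasing weight, breaking
ties by the order from Step~1. Let $K_i$ be the subgroup of~$H_t$ that fixes
every member of $\calP_1,\dots,\calP_{i-1}$. Call $\calP_i$ \emph{active} if
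$K_i$ acts nontrivially on it. One batch finds the active systems: apply
\eqref{eq:order} to~$\calP_i$, with $Z$ obtained from~$X_t$ by appending all
members of the preceding systems.

\item[\it Step 5.]
Obtain $X_{t+1}$ from~$X_t$ by appending the chosen markings of all active
systems, in the order of the list.
\end{description}

\begin{lemma}\label{lem:active}
In round~$t$, the following holds.
\begin{enumerate}
\item The group $H_t$ is transitive on the tuples that consist of one marking for
each active system.
\item If $h\in H_t$ acts trivially on all active $\calP_j$ with $j\le i$, then
it acts trivially on~$\calP_i$.
\end{enumerate}
\end{lemma}

\begin{proof}
{\bf 1.} The subgroup~$K_i$ is normal in~$H_t$. If $\calP_i$ is active, then
$K_i$ induces a nontrivial normal subgroup of~$H_t^{\calP_i}$. By
Lemma~\ref{lem:marking}, it is transitive on the markings of~$\calP_i$. It also
fixes the markings of all preceding systems. Hence we can transform one tuple
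into another, entry by entry.

{\bf 2.} Let $j\le i$ and $h\in K_j$. Then $h$ acts trivially on~$\calP_j$, by
assumption if $\calP_j$ is active and by definition if it is not. Thus
$h\in K_{j+1}$, and the claim follows by induction.
\end{proof}

\begin{lemma}\label{lem:canonical}
The algorithm computes a canonical labeling.
\end{lemma}

\begin{proof}
Let $X\cong Y$. We show by induction that $X_t\cong Y_t$, and that \emph{every}
isomorphism $\phi$ from $X_t$ to~$Y_t$ takes the stack of each vertex~$v$ at the
start of round~$t$ to the stack of~$v^\phi$.

Assume this for~$t$. Every such~$\phi$ preserves the values computed in Step~1.
Apart from the choice of markings, Steps 2--4 depend only on the stacks, these
values, and the orders of induced groups. Therefore $\phi$ respects the new
stacks and the list of active systems. It takes the markings chosen for~$X_t$ to
some markings of the active systems of~$Y_t$. By Lemma~\ref{lem:active}.1, we
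can compose~$\phi$ with an automorphism of~$Y_t$ so that these become the chosen
ones. Thus $X_{t+1}\cong Y_{t+1}$. Any isomorphism between these graphs is also
one from $X_t$ to~$Y_t$, so it respects the new stacks.

It follows that the two runs stop in the same round~$t$, and that an isomorphism
from $X_t$ to~$Y_t$ preserves the final numbering.
\end{proof}

It remains to count the rounds. We put $H_t=1$ for all times after the algorithm
has stopped.

\begin{lemma}\label{lem:deadline}
\mbox{}
\begin{enumerate}
\item A system pushed in round~$t$ with weight~$w$ is frozen at time $t+w$.
\item Suppose that $\calU$ lies on a stack at the start of round~$t$ and that all
systems above it are frozen at time~$t$. Then $\calU$ is frozen at time
$t+\lfloor\log\ord_t(\calU)\rfloor$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use induction on~$b$ to prove, for all~$t$ at once, Part~1 for $w\le b$ and
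Part~2 for $\lfloor\log\ord_t(\calU)\rfloor\le b$. The case $b=0$ is trivial.
Let $b\ge1$.

{\bf 1.} Suppose that $\calP_i$ has weight~$b$ in round~$t$. Consider an active
$\calP_j$ with $j\le i$. Its weight is at most~$b$, and $H_{t+1}$ stabilizes its
marking. Hence $\lfloor\log\ord_{t+1}(\calP_j)\rfloor\le b-1$. Furthermore,
$\calP_j$ is on top of a stack at the start of round $t+1$. By Part~2 for $b-1$,
it is frozen at time $t+b$. Lemma~\ref{lem:active}.2 now shows that $\calP_i$ is
frozen at that time too.

{\bf 2.} Suppose that $\lfloor\log\ord_t(\calU)\rfloor=b$. In round~$t$, a
quotient~$\calP$ of~$\calU$ is pushed directly onto~$\calU$. Its weight~$w$
satisfies $2^w\le\ord_t(\calP)\le\ord_t(\calU)$, so $w\le b$. Let $t'$ be the
first time at which $\calP$ is frozen. By Part~1, $t'\le t+w$. At the start of
round~$t'$, the stack still contains $\calU$ and~$\calP$. Everything
above~$\calP$ is a quotient of~$\calP$ and is therefore frozen. Since $H_{t'}$
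lies in the kernel of the action of~$H_t$ on~$\calP$,
\[
\ord_{t'}(\calU)\le\ord_t(\calU)/\ord_t(\calP)\le2^{-w}\ord_t(\calU).
\]
By Part~2 for $b-w$, the system~$\calU$ is frozen at time $t'+b-w\le t+b$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:canon}]
Fix a vertex~$v$. Consider a round in which its stack is empty after popping,
but its orbit is not~$\{v\}$. A block system of this orbit is pushed, say with
$m\ge2$ blocks. By Lemma~\ref{lem:deadline}.1 and~\eqref{eq:weight}, it is frozen
after $O(\log^2m)$ rounds. Then the stack is emptied again, and the orbit of~$v$
has shrunk by a factor of at least~$m$. The successive values $m_1,m_2,\dots$
have product at most~$n$. Hence $v$ becomes a fixed point after
$\sum_jO(\log^2m_j)=O(\log^2n)$ rounds. This bound holds for all~$v$, so it
bounds the number of rounds.

A round makes four batches of queries and lengthens each color by at most $n^2$
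bits. Its other work consists of sorting, multiplying integers, and computing
components and distances in graphs, with $O(\log n)$ repetitions in Step~2. All
of this is in \NC. The claim about space follows as well, since polylogarithmic
space is closed under composing polylogarithmically many functions when all
intermediate results have polynomial length.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:search}]
Run the algorithm on $X$ and~$Y$ side by side. Merge the current batches of the
two runs into one list, and test all pairs in the list for isomorphism. As the
value of~$f$ on a graph, use the position of the first list entry isomorphic to
it. The algorithm and its analysis compare values of~$f$ only within such a
list. Therefore, if $X\cong Y$, the two numberings define an isomorphism.

Let the vertices of~$X$ be $1,\dots,n$. In parallel for all $i<j$, find an
isomorphism from $(X;1,\dots,i-1,i)$ to $(X;1,\dots,i-1,j)$ if there is one.
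These isomorphisms generate $\Aut(X)$.
\end{proof}

\section{Gluing conjugators}\label{s:gluing}

We turn to Theorem~\ref{thm:one}. From now on, all algorithms are sequential.
For $A\le\Sym(\Omega)$ and $B\le\Sym(\Omega')$, a \emph{conjugator} is a
bijection $c\colon\Omega\to\Omega'$ such that $A^c=c^{-1}Ac$ equals~$B$. The set
$\Conj(A,B)$ of conjugators is empty or a coset of the normalizer of~$A$. Groups
are given by generators, and cosets by a group and a representative.

We use the standard polynomial-time algorithms for permutation
groups~\cite{KL90,Luks93,Ser03}. They compute orders, orbits, blocks, kernels,
preimages, stabilizers of points, subgroups of polynomial index with a
membership test, socles, Fitting subgroups, and components. They also test
whether a map on generators extends to a homomorphism, and they find the
elements that induce a given automorphism on a normal subgroup. In addition, we
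need the following results.

\begin{description}
\item[(F1)] (Kantor~\cite{Kan85,Kan90}) In polynomial time one can find a Sylow
subgroup~$P$ of~$A$, conjugate it in~$A$ to any other, and compute $N_\Gamma(P)$
for any $\Gamma\trianglerighteq A$.
\item[(F2)] Given a coset of a solvable permutation group, in polynomial time one
can find the subcoset that takes one coloring of the domain to another
(Luks~\cite{Luks82}), and the subcoset that conjugates one permutation group to
another (Luks and Miyazaki~\cite{LM11}).\footnote{The main theorem of~\cite{LM11}
computes $N_S(A)$ for solvable~$S$ and arbitrary~$A$. To conjugate $A$ to~$B$,
apply it to $S\wr\Sym(2)$ and $A\times B$ on two copies of the domain.}
\item[(F3)] The isomorphisms between two nonabelian simple permutation groups can
be listed, modulo inner automorphisms, in polynomial time
\cite{Kan85,LM11}. By the classification, $|\Out(T)|=O(\log|T|)$ for every
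nonabelian simple group~$T$.
\item[(F4)] (Guralnick, Maróti, and Pyber~\cite{GMP17}) A transitive group of
degree~$r$ has index $2^{O(r)}$ in its normalizer in $\Sym(r)$. For a primitive
group the index is~$O(r)$.
\item[(F5)] (Wiebking~\cite{Wie20}) For groups of degree~$r$, the coset
$\Conj(A,B)$ can be computed in time~$2^{O(r)}$.
\end{description}

\begin{definition}
A \emph{tame coset} for $(A,B)$ is a set $\Gamma c\subseteq\Conj(A,B)$ such that
$A\le\Gamma$ and $\Gamma/A$ is solvable. The empty set also counts as tame.
\end{definition}

In particular, $Ac$ is tame for any conjugator~$c$.

\begin{lemma}\label{lem:sylow}
Let $A\le\Gamma$ and $\Gamma c\subseteq\Conj(A,B)$. Let $P$ and~$Q$ be Sylow
2-subgroups of $A$ and~$B$. The elements of~$\Gamma c$ that conjugate $P$ to~$Q$
form a coset of $N_\Gamma(P)$, which is computable in polynomial time. If
$\Gamma/A$ is solvable, then so is $N_\Gamma(P)$.
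\end{lemma}

\begin{proof}
The first claim follows from Sylow's theorem and~(F1). For the second,
$N_\Gamma(P)/N_A(P)$ embeds in~$\Gamma/A$, and $N_A(P)/P$ has odd order and is
solvable by the Feit--Thompson theorem.
\end{proof}

\begin{lemma}\label{lem:restrict}
Let $A\le\hat A$ and $B\le\hat B$, and let $\calT$ be a tame coset for
$(\hat A,\hat B)$. Suppose that we are given Sylow 2-subgroups
$P,Q,\hat P,\hat Q$ of $A,B,\hat A,\hat B$ such that every $c\in\calT$ with
$A^c=B$ and $P^c=Q$ satisfies $\hat P^c=\hat Q$. Then $\calT\cap\Conj(A,B)$ is
a tame coset for $(A,B)$ and is computable in polynomial time.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:sylow} and~(F2), we can compute
\[
\calT_0=\{c\in\calT:\ \hat P^c=\hat Q,\ A^c=B\}.
\]
This set is empty or a coset of a solvable group normalizing~$A$. Hence
$A\calT_0$ is tame, and it lies in $\calT\cap\Conj(A,B)$. Conversely, if $c$ is
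in this intersection, then $P^{ac}=Q$ for some $a\in A$, and $ac\in\calT_0$.
\end{proof}

\begin{lemma}\label{lem:two}
Suppose that $A$ and~$B$ preserve each part of the disjoint unions
$\Omega_1\cup\Omega_2$ and $\Omega_1'\cup\Omega_2'$, respectively. Let $\calT_i$
be a tame coset for $(A^{\Omega_i},B^{\Omega_i'})$. Then
$(\calT_1\times\calT_2)\cap\Conj(A,B)$ is tame and computable in polynomial time.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:restrict} with $\hat A=A^{\Omega_1}\times A^{\Omega_2}$ and
$\hat P=P^{\Omega_1}\times P^{\Omega_2}$, and with $\hat B$ and~$\hat Q$ defined
in the same way.
\end{proof}

\begin{lemma}\label{lem:blocks}
Suppose that $A$ and~$B$ preserve partitions $\Sigma$ and~$\Sigma'$ of their
domains and act transitively on them. Let $\Delta\in\Sigma$ and
$\Delta'\in\Sigma'$. Let $\calT_1$ and~$\calT_2$ be tame cosets for
$(A^\Sigma,B^{\Sigma'})$ and $(A_\Delta^\Delta,B_{\Delta'}^{\Delta'})$. Let
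$\calT_0$ consist of all $c\in\Conj(A,B)$ that take $\Sigma$ to~$\Sigma'$ and
$\Delta$ to~$\Delta'$, inducing elements of $\calT_1$ and~$\calT_2$. Then
$A\calT_0$ is tame and computable in polynomial time.
\end{lemma}

\begin{proof}
Write $\Sigma=\{\Delta_1,\dots,\Delta_r\}$ with $\Delta_1=\Delta$. Choose
$a_i\in A$ taking $\Delta$ to~$\Delta_i$, with $a_1=1$. Let $K$ be the kernel
of~$A$ on~$\Sigma$, and put
\[
\hat K=K^{\Delta_1}\times\dots\times K^{\Delta_r},\qquad\hat A=A\hat K.
\]
Let $D$ be the group induced by~$A_\Delta$ on the disjoint union of $\Sigma$
and~$\Delta$. Define $\hat B$ and~$D'$ from~$B$ in the same way. We first solve
the problem for $\hat A$ and~$\hat B$, using the following description.
\begin{itemize}
\item[$(*)$] A permutation~$g$ preserving~$\Sigma$ lies in~$\hat A$ iff it induces
an element of~$A^\Sigma$, and $a_iga_j^{-1}$ induces an element of~$D$ whenever
$\Delta_i^g=\Delta_j$.
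\end{itemize}
The conditions are necessary because $\hat A_\Delta=A_\Delta\hat K$ induces~$D$.
They are preserved when $g$ is multiplied by an element of~$A$. To prove
sufficiency, we may therefore assume that $g$ is trivial on~$\Sigma$. The
conditions then say that $g$ acts on each~$\Delta_i$ as an element
of~$K^{\Delta_i}$, that is, $g\in\hat K$.

The elements of~$\calT_1$ taking $\Delta$ to~$\Delta'$ form a tame coset for the
two stabilizers. Combining it with~$\calT_2$ by Lemma~\ref{lem:two}, we obtain a
tame coset~$\calD$ for $(D,D')$. If $\calD$ is empty, so is~$\calT_0$. Otherwise,
let $\calL$ be the set of all $c\in\Conj(\hat A,\hat B)$ that take $\Sigma$
to~$\Sigma'$ and $\Delta$ to~$\Delta'$, inducing an element of~$\calD$.

Every $d=(\sigma,\lambda)\in\calD$ lifts to~$\calL$. To see this, choose
$b_i\in B$ acting on~$\Sigma'$ as $\sigma^{-1}a_i\sigma$, with $b_1=1$. Define
$c$ on~$\Delta_i$ as $a_i^{-1}\lambda b_i$. Then $c$ induces~$d$. If
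$g\in\hat A$ takes $\Delta_i$ to~$\Delta_j$, then $b_ig^cb_j^{-1}$ acts on
$\Sigma'$ and~$\Delta'$ as $d^{-1}(a_iga_j^{-1})d$, which is in~$D'$. By~$(*)$
for~$\hat B$, we have $g^c\in\hat B$. The same argument applies to~$c^{-1}$, so
$\hat A^c=\hat B$.

Two lifts of~$d$ differ by a permutation~$u$ that normalizes~$\hat A$ and is
trivial on $\Sigma$ and on~$\Delta$. The commutator $a_iua_i^{-1}u^{-1}$ lies
in~$\hat A$ and is trivial on~$\Sigma$, so it lies in~$\hat K$. Restricting it
to~$\Delta$ shows that $u$ acts on~$\Delta_i$ as an element of~$K^{\Delta_i}$.
Thus the lifts of~$d$ form one coset of $\prod_{i>1}K^{\Delta_i}$.

We can therefore compute~$\calL$ by lifting a representative of~$\calD$ and its
products with the generators. It is a coset of a group containing~$\hat A_\Delta$,
and the quotient by~$\hat A_\Delta$ is solvable because $\calD$ is tame. Hence
$\hat A\calL=A\calL$ is tame for $(\hat A,\hat B)$.

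Now let $P$ and~$Q$ be Sylow 2-subgroups of $A$ and~$B$, and put
\[
\hat P=P\cdot\prod_{i=1}^r(P\cap K)^{\Delta_i}.
\]
This is a Sylow 2-subgroup of~$\hat A$, since it meets~$\hat K$ in a Sylow
subgroup and induces a Sylow subgroup of~$A^\Sigma$. Define $\hat Q$ likewise.
All elements of~$A\calL$ take $\Sigma$ to~$\Sigma'$, so Lemma~\ref{lem:restrict}
applies. It yields $A\calL\cap\Conj(A,B)$, and this is $A\calT_0$ because
$\calL\cap\Conj(A,B)=\calT_0$.
\end{proof}

\section{Conjugators of primitive and transitive groups}\label{s:primitive}

Normalizers of primitive groups were computed in quasipolynomial time by
Roney-Dougal and Siccha~\cite{RS20} and Chang and Roney-Dougal~\cite{CR21}, and
in polynomial time for non-regular socles by Siccha~\cite{Sic20}. We need
polynomial time in all cases, so we give a full proof. The affine case requires
the most work.

Let $G$ be an irreducible group of linear maps on a vector space~$V$
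over~$\mathbb F_p$. Call a nonzero subspace~$W$ a \emph{summand} if $V$ is the
direct sum of the distinct images of~$W$ under~$G$. The group is \emph{linearly
primitive} if $V$ is the only summand. We use standard facts on Clifford theory
and the generalized Fitting subgroup, for which see~\cite{Asc00}.

\begin{lemma}\label{lem:linear}
Let $E$ and~$E'$ be linearly primitive groups on spaces $W$ and~$W'$ of size at
most~$m$. In time $m^{O(1)}$ one can list linear conjugators
$\lambda_1,\lambda_2,\dots$ such that every linear conjugator from $E$ to~$E'$
lies in some~$E\lambda_i$.
\end{lemma}

\begin{proof}
Put $d=\dim W\le\log m$ and $\ell=2+\log\log m$. By Clifford's theorem, $W$ is a
homogeneous module for every normal subgroup of~$E$. In particular, an abelian
normal subgroup spans a field and is cyclic. Let $Z$ be an abelian normal
subgroup of largest order, and let $C=C_E(Z)$. Since $E/C$ acts faithfully on
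the field spanned by~$Z$, we have $|E:C|\le d$.

The group $R=\Fit(C)$ has center~$Z$. Its nilpotency class is at most~2.
Otherwise the next-to-last nontrivial term of its lower central series would be
abelian, and together with~$Z$ it would generate a larger abelian normal subgroup
of~$E$. Conjugation by~$R$ multiplies each $x\in R$ by the scalars $[x,y]\in Z$.
Distinct cosets of~$Z$ give distinct characters $y\mapsto[x,y]$, so coset
representatives are linearly independent matrices. Thus $|R:Z|\le d^2$ and
$|\Fit(E)|\le d^3m$. We can therefore list $\Fit(E)$ and find~$Z$. The same bound
holds for~$E'$.

Let $\Lambda$ be the product of the components of~$E$, and let $t$ be their
number. They centralize~$Z$, so they are also the components of~$C$. By the
maximality of~$Z$, the center of~$\Lambda$ lies in~$Z$. Over the algebraic
closure, an irreducible constituent of~$W$ for~$\Lambda$ is faithful, by
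homogeneity. It is a tensor product of $t$ modules of dimension at least~2, so
$t\le\log d$. By~(F3), each simple quotient of a component has $O(\log^2m)$ outer
automorphisms. Hence $|\Out(\Lambda)|=2^{O(\ell^2)}$.

Put $D=Z\Lambda$, a normal subgroup with center~$Z$. At most
$(d^2)^{2\log d}\cdot d^2=2^{O(\ell^2)}$ automorphisms of~$R$ are trivial on~$Z$.
The generalized Fitting subgroup $R\Lambda$ of~$C$ contains its own centralizer,
which is therefore~$Z$. So an element of~$C$ that is trivial on~$R$ and inner
on~$\Lambda$ lies in~$D$. We conclude that
\[
q:=|E:D|=2^{O(\ell^2)}.
\]

We now list the isomorphisms from $E$ to~$E'$, up to inner automorphisms induced
by~$\Lambda$. We may assume $|E|=|E'|$. The restriction of an isomorphism to~$D$
is determined by the image in $\Fit(E')$ of a generator of~$Z$, a bijection
between the components, and isomorphisms between their simple
quotients.\footnote{The simple quotient of a component acts faithfully on the
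orbits of its center. An isomorphism of simple quotients has at most one lift.
To find it, pair the generators of the component with arbitrary preimages of
their images. If the lift exists, its graph is the derived subgroup of the group
generated by these pairs.} By~(F3), we can list $m^{O(1)}$ candidates. Keep those
that define an isomorphism~$\theta$ from~$D$ onto a normal subgroup~$D'$ of~$E'$.
Fix such a~$\theta$, and put $Z'=Z^\theta$. Then $|C_{E'}(D')|\le q|Z|$.

Choose $e_1,\dots,e_s$ generating~$E$ modulo~$D$, with $s\le\log q$, and let
$E_i=\langle D,e_1,\dots,e_i\rangle$. Consider the homomorphisms from $E_i$
to~$E'$ that extend~$\theta$. The image of each~$e_j$ induces a prescribed
automorphism on~$D'$, so it lies in a known coset of $C_{E'}(D')$. This leaves at
most $q^s$ possibilities for the homomorphism modulo~$Z'$. If $\phi$ and~$\psi$
agree modulo~$Z'$, then $x\mapsto(x^\phi)^{-1}x^\psi$ is a 1-cocycle of $E_i/D$
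with values in~$Z'$. The group of cocycles embeds in~$(Z')^s$, so it has at most
$s$ generators. There are at most $|Z|$ coboundaries, and the cohomology group
has exponent at most~$q$. Hence there are at most $|Z|q^s$ cocycles, and at most
\[
|Z|\,q^{2s}\le m\,2^{O(\ell^4)}=m^{O(1)}
\]
homomorphisms. We list them for $i=1,\dots,s$ in turn, trying each possible image
of~$e_i$ with each homomorphism from the previous list.

Finally, since $E$ is irreducible, a linear conjugator inducing a given
isomorphism is determined by the image of one nonzero vector. We try all images.
\end{proof}

\begin{lemma}\label{lem:primitive}
For primitive groups $L$ and~$L'$ of degree~$m$, the coset $\Conj(L,L')$ is
computable in polynomial time.
\end{lemma}

\begin{proof}
Suppose first that $L$ has a nonabelian minimal normal subgroup
$N=T_1\times\dots\times T_r$. Let $\mu\ge5$ be the least degree of a faithful
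action of the simple group~$T_1$. By the O'Nan--Scott theorem, $m\ge\mu^{r/2}$.
Since $|\Out(T_1)|=O(\mu\log\mu)$, both $2^r$ and $|\Out(T_1)|^r$ are polynomial
in~$m$.

A conjugator takes $N$ to one of the at most two minimal normal subgroups~$N'$
of~$L'$. The group~$L$ is transitive on the factors of~$N$. By (F4) and~(F5), we
can list the conjugators between the actions on the factors of $N$ and~$N'$,
modulo the action of~$L$. For each of them, we list by~(F3) the isomorphisms
between corresponding factors, modulo inner automorphisms. This gives $m^{O(1)}$
isomorphisms from $N$ to~$N'$, and every coset $Lc\subseteq\Conj(L,L')$ has an
element inducing one of them. As $N$ is transitive, this element is determined
by the image of one point. We try all images.

In the remaining case, $L=V\rtimes G$ and $L'=V'\rtimes G'$ are affine groups,
where $G$ and~$G'$ are irreducible over~$\mathbb F_p$. Up to a translation, a
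conjugator is a linear conjugator from $G$ to~$G'$.

For each nonzero $v\in V$ there is a smallest summand~$W(v)$ containing~$v$, and
we compute it by the usual closure procedure. Start with the span~$U$ of~$v$. If
the distinct images of~$U$ are linearly dependent, find a minimal dependent set
of images; it suffices to look among $\dim V+1$ of them. Translate this set so
that it contains~$U$, replace~$U$ by its sum, and repeat. If $U$ lies in a
summand~$W$, then by minimality the whole dependent set lies in~$W$. Once the
images are independent, $U$ is a summand by irreducibility.

Choose $W=W(v)$ of least dimension. The group $E=G_W^W$ is irreducible, since
the images of a proper invariant subspace of~$W$ would not span~$V$. It is
linearly primitive, since a summand for~$E$ is also one for~$G$. A linear
conjugator takes~$W$ to one of the at most $m$ summands $W'=W'(v')$ of least
dimension for~$G'$. We try each of them.

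Let $\Sigma$ consist of the sets $W^g\setminus\{0\}$ for $g\in G$, and define
$\Sigma'$ from~$W'$ similarly. Then $|\Sigma|\le\log m$. Apply
Lemma~\ref{lem:blocks} to the actions of $G$ and~$G'$ on the unions of $\Sigma$
and~$\Sigma'$. As~$\calT_1$, use each coset of~$G^\Sigma$ provided by (F4)
and~(F5). As~$\calT_2$, use each coset~$E\lambda_i$ provided by
Lemma~\ref{lem:linear}. Every resulting conjugator is linear on one image of~$W$,
hence on all of them, and so it extends to a linear conjugator on~$V$.
Conversely, every linear conjugator taking $W$ to~$W'$ is obtained in this way.
\end{proof}

A \emph{chain} for a transitive group~$A$ on~$\Omega$ is a sequence of block
systems $\Sigma_0,\dots,\Sigma_h$ that starts with~$\{\Omega\}$ and ends with the
partition into single points, such that $\Sigma_j$ refines~$\Sigma_{j-1}$ and the
stabilizer of a block of~$\Sigma_{j-1}$ acts primitively on the blocks
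of~$\Sigma_j$ inside it.

\begin{lemma}\label{lem:transitive}
There is a constant~$\kappa$ with the following property. Given transitive
groups $A$ and~$B$ of degree~$n$ and a chain for each, one can compute in
polynomial time the set of conjugators that take the first chain to the second.
If this set is a nonempty coset~$\Gamma c$, one also finds a subgroup~$\Gamma^0$
such that $A\le\Gamma^0\le\Gamma$, the quotient $\Gamma^0/A$ is solvable, and
$|\Gamma:\Gamma^0|\le n^\kappa$.
\end{lemma}

\begin{proof}
For $j=0,\dots,h$, we compute a list of tame cosets whose union is the set of
chain-preserving conjugators between the actions on $\Sigma_j$ and~$\Sigma_j'$.
The case $j=0$ is trivial. For $j>0$, fix blocks $\Delta\in\Sigma_{j-1}$ and
$\Delta'\in\Sigma_{j-1}'$. Their stabilizers induce primitive groups $L$
and~$L'$, say of degree~$m_j$. By Lemma~\ref{lem:primitive} and~(F4), we can
split $\Conj(L,L')$ into at most $m_j^\kappa$ cosets of~$L$. Combine each of them
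with each member of the previous list by Lemma~\ref{lem:blocks}. Every conjugator
can be multiplied by an element of~$A$ so that it takes $\Delta$ to~$\Delta'$.
Hence the new list has the required union.

The final list has at most $\prod_jm_j^\kappa=n^\kappa$ members and
covers~$\Gamma c$. Take $\Gamma^0$ to be the group of its largest member.
\end{proof}

\section{Finding an isomorphism with one batch}\label{s:one}

If $X\cong Y$, all isomorphisms from $X$ to~$Y$ induce the same bijection between
the orbitals of $\Aut(X)$ and those of $\Aut(Y)$. We call it the \emph{orbital
correspondence}. It is determined by the answers to the queries
$(X;u,v)\cong(Y;u',v')$.

\begin{lemma}\label{lem:known}
Given isomorphic colored graphs $X$ and~$Y$, generators of $A=\Aut(X)$ and
$B=\Aut(Y)$, and the orbital correspondence, one can find an isomorphism from
$X$ to~$Y$ in polynomial time, without any oracle.
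\end{lemma}

\begin{proof}
Let $\Omega_1,\dots,\Omega_s$ be the orbits of~$A$, and choose a chain for
each~$A^{\Omega_i}$. Block systems are unions of orbitals. The orbital
correspondence therefore gives us the orbit~$\Omega_i'$ of~$B$ and the chain on
it to which every isomorphism takes these. By Lemma~\ref{lem:transitive}, we
obtain a coset~$\Gamma_ic_i$ containing the restrictions of all isomorphisms
to~$\Omega_i$, along with a subgroup~$\Gamma_i^0$.

Choose Sylow 2-subgroups $P$ of~$A$ and $Q$ of~$B$. Some isomorphism~$g$
conjugates $P$ to~$Q$. The groups $P^{\Omega_i}$ and $Q^{\Omega_i'}$ are Sylow
2-subgroups of $A^{\Omega_i}$ and~$B^{\Omega_i'}$. Using Lemma~\ref{lem:sylow},
compute the subcoset $S_id_i$ of~$\Gamma_ic_i$ that conjugates the first to the
second. The group $S_i\cap\Gamma_i^0$ is solvable by the same lemma, and it has
index at most~$n^\kappa$ in~$S_i$. The coset $\prod_iS_id_i$ contains~$g$. All
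its elements preserve colors, since they take each $\Omega_i$ onto~$\Omega_i'$.

Starting with this coset, we process the pairs $(i,j)$ one at a time. Each time
we keep the elements that preserve adjacency and non-adjacency on
$\Omega_i\times\Omega_j$. Let $Sd$ be the current coset. The elements of~$S$
whose $i$th and $j$th components lie in $\Gamma_i^0$ and~$\Gamma_j^0$ form a
subgroup~$S^0$ of index at most~$n^{2\kappa}$. It induces a solvable group on
$\Omega_i\times\Omega_j$. Split $Sd$ into cosets of~$S^0$, and apply~(F2) to the
induced action of each, with pairs colored by adjacency. The union of the
preimages of the results is the next coset. The last coset contains~$g$ and
consists of isomorphisms.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:one}]
Let the vertices of~$X$ be $1,\dots,n$. The batch contains the queries
\begin{equation}\label{eq:batch}
(X;1,\dots,i-1,x_1,x_2,x_3,x_4)\cong(X;1,\dots,i-1,y_1,y_2,y_3,y_4)
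\end{equation}
for all~$i$ and all vertices $x_1,\dots,x_4,y_1,\dots,y_4$, which need not be
distinct. It also contains the analogous queries for~$Y$, and all queries
$(X;u,v)\cong(Y;u',v')$.

Let $A_i$ be the pointwise stabilizer of $1,\dots,i$ in $\Aut(X)$. We compute
$A_n=1,A_{n-1},\dots,A_0$ in this order. Suppose that $A_i$ is known. The answers
to~\eqref{eq:batch} give the orbit of~$i$ under~$A_{i-1}$. For each $j\ne i$ in
this orbit, we proceed as follows.

\begin{description}
\item[\it Step 1.]
Find a vertex~$k$ such that the graphs
\[
X'=(X;1,\dots,i-1,i,k)\quad\text{and}\quad X''=(X;1,\dots,i-1,j,i)
\]
are isomorphic. It exists: if $g\in A_{i-1}$ takes $i$ to~$j$, we can take
$k=i^{g^{-1}}$. The answers to~\eqref{eq:batch} identify such a vertex.
\item[\it Step 2.]
Compute $\Aut(X')$ and $\Aut(X'')$. They are the stabilizers of $k$ and of~$j$ in
the known group~$A_i$.
\item[\it Step 3.]
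Read off the orbital correspondence for $X'$ and~$X''$ from the answers
to~\eqref{eq:batch} with $(x_1,x_2)=(i,k)$ and $(y_1,y_2)=(j,i)$.
\item[\it Step 4.]
Find an isomorphism from $X'$ to~$X''$ by Lemma~\ref{lem:known}. It is an element
of~$A_{i-1}$ that takes $i$ to~$j$.
\end{description}

These elements generate $A_{i-1}$ together with~$A_i$. In the end we have
$\Aut(X)$, and we compute $\Aut(Y)$ in the same way. The remaining answers tell
us whether $X\cong Y$ and, if so, give the orbital correspondence. One more
application of Lemma~\ref{lem:known} produces an isomorphism from $X$ to~$Y$.
\end{proof}

\end{document}
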